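# Synchronizing automata have reset words of subcubic length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every synchronizing automaton with $n$ states has a reset word of length $O(n^3/(\log\log n)^{1/3})$. The best previous bound was $0.1654\,n^3+o(n^3)$. The main step shows that, in a strongly connected synchronizing automaton, every set of $\varepsilon n$ states contains two states that are merged by a word of length at most $n^{2-c(\varepsilon)}$.

## 1. Introduction

An automaton consists of a set $Q$ of $n$ states and a finite alphabet of maps $Q\to Q$. Words act on the right, and $Kw^{-1}=\{x:xw\in K\}$. The *rank* of a word $w$ is $|Qw|$. A word of rank 1 is a *reset word*, and an automaton that has one is *synchronizing*.

Černý's conjecture [3] states that a synchronizing automaton has a reset word of length at most $(n-1)^2$. All known general upper bounds are cubic:

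| Bound | Source |
|---|---|
| $(n^3-n)/6$ | Frankl [4] and Pin [7] |
| about $0.1664\,n^3+O(n^2)$ | Szykuła [9] |
| $0.1654\,n^3+o(n^3)$ | Shitov [8] |

Shitov's bound is still the record in 2026 [10, 11]. The survey [10] describes a route to a subcubic bound that depends on an open conjecture about avoiding words. We prove a subcubic bound unconditionally.

**Theorem 1.** Every synchronizing automaton with $n$ states has a reset word of length $O\big(n^3/(\log\log n)^{1/3}\big)$.

The implied constant is absolute. The improvement is asymptotic, and Černý's conjecture itself remains open.

The Frankl–Pin bound for merging two states of a given set of size $\varepsilon n$ is about $(1-\varepsilon)^2n^2/2$. We improve its exponent, and Theorem 1 follows.

**Theorem 2.** Let $n$ be sufficiently large and let $10(\log\log n)^{-1/3}\le\varepsilon\le1$. In a strongly connected synchronizing automaton with $n$ states, every set of at least $\varepsilon n$ states contains two distinct states that are merged by a word of length at most $n^{2-c}$, where $c=5^{-40/\varepsilon^3}$.

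**Method.** We start from the idea that Behague and Johnson [1] used to bound $k$-set rendezvous times. By strong connectivity, a state into which several states have already merged can be moved anywhere with fewer than $n$ letters. Unless this lowers the rank substantially, most potential partners at the destination are occupied, so the state can absorb one more.

We count occupied kernel classes of a long random word instead of occupied states. This word serves only in the analysis, and may be far longer than the words we construct. We choose it so long that prepending a short word empties few classes, but not so long that it brings any pair much closer to merging (Sections 3–5). An entropy argument finds one destination with many partners (Section 6). Moving every state to that destination then shows that most partners survive any given short word (Section 7).

We also use the standard ascending-chain argument from linear algebra (see [2, 10]) and a weighted form of a lemma of Hajnal [6]. The martingales are inspired by Friedman's weights [5].

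## 2. Reduction to an absorption property

The *level* $\ell(x,y)$ of a pair of states is the length of a shortest word $w$ with $xw=yw$. A letter lowers the level by at most 1. A set is *$t$-separated* if all pairs of distinct elements in it have level greater than $t$.

**Proposition 3.** Consider a strongly connected synchronizing automaton with $n$ sufficiently large. Let
$$\frac1{\log\log n}\le\varepsilon\le1,\qquad(\log n)^{-1/10}\le\gamma\le\frac12,\qquad L=\lfloor n^{2-\gamma}\rfloor,\qquad D=n^{2-\gamma/4}.$$
Suppose that there is a $D$-separated set $T$ with $|T|\ge\varepsilon n$. Let $H\subseteq Q$ be such that every $L$-separated set has at most $\varepsilon n/2$ elements outside $H$.

Call $x\in Q$ *absorbing* if for every word $v$ with $|v|\le L/2$ there is $z\in H$ with $0<\ell(xv,zv)\le D$. Then at least $\varepsilon n/4$ states are absorbing.

*Proof of Theorem 2.* Put $r=\lceil2/\varepsilon\rceil$ and $J=\lceil4r/\varepsilon\rceil$, so that $rJ+1\le40/\varepsilon^3$. For $1\le j\le rJ+1$ put $\gamma_j=5^{-j}$. Then $\gamma_j\ge c\ge(\log n)^{-1/10}$. Let $L_j,D_j$ be the corresponding values of $L,D$. For large $n$,
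$$D_1+\dots+D_j\le L_{j+1}/2\qquad(j\le rJ).\tag{1}$$
Put $\theta_k=L_{(r-k)J+1}$, so that $n^{2-c}\ge\theta_0>\dots>\theta_r$. Suppose for a contradiction that some set $T$ with $|T|\ge\varepsilon n$ is $\theta_0$-separated.

Start with $H=\emptyset$ and $k=0$. While some $\theta_{k+1}$-separated set has more than $\varepsilon n/2$ elements outside $H$, add that set to $H$ and increase $k$ by 1. This stops with $k<r$. At that point $H$ is a union of $k$ sets, each $\theta_k$-separated.

Proposition 3 applies to $T$ and $H$ for each of the $J$ indices $j$ with $\theta_{k+1}\le L_j<\theta_k$. Hence some state $x$ is absorbing for at least $\varepsilon J/4\ge r$ of these indices.

Go through $r$ such indices in increasing order, starting with the empty word $v$. At index $j$, choose $z\in H$ with $0<\ell(xv,zv)\le D_j$, and append to $v$ a shortest word merging $xv$ and $zv$. This is possible by (1). Each $z$ is new, because the earlier ones have already merged with $x$.

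The final word has length at most $\theta_k$ and merges $r$ distinct elements of $H$. Two of them lie in the same $\theta_k$-separated set, a contradiction. ∎

*Proof of Theorem 1.* A synchronizing automaton has a unique strongly connected component that is closed under all letters. Moving the states into it one at a time takes at most $n^2$ letters. So we may assume that the automaton is strongly connected and that $n$ is large.

Take $\varepsilon=10(\log\log n)^{-1/3}$, and repeatedly merge a pair of distinct states of least level in the current image. Each merge costs at most $n^{2-c}$ while the image has at least $\varepsilon n$ states, and at most $n^2$ afterwards. The total is at most $n^{3-c}+\varepsilon n^3=O(\varepsilon n^3)$, since $c\ge(\log n)^{-1/10}$. ∎

The rest of the paper proves Proposition 3.

**Conventions.** Put
$$\lambda=\lceil\log n\rceil,\qquad\eta=\varepsilon/64,\qquad C=8\lceil10\log(2/\varepsilon)\rceil,\qquad M_0=n^C.$$
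From now on, constants in $O(\cdot)$ and $\Omega(\cdot)$ may include fixed powers of $\varepsilon$. Since $1/\varepsilon\le\log\log n$, we still have $O(1/\lambda)=o(1)$. A quantity is *negligible* if it is at most $\exp(-\Omega(\lambda^2))$. It remains negligible after multiplication by fixed powers of $M_0$. Note also that $\exp(\sqrt\lambda)=n^{o(\gamma)}$.

## 3. Random steps

For $x,y\in Q$ fix a word $u_{xy}$ of length less than $n$ that sends $x$ to $y$. Fix a set $\mathcal U$ of at most $n^2$ words of length less than $n$ whose transition matrices span the same space as those of all words of length less than $n$. Let $R$ be a probability distribution on words of length at most $L$, to be chosen in Section 4.

A *step* is a random word $U$ generated as follows. First draw a word from one of three sources, each with probability $1/3$:

1. $u_{xy}$, with $x$ and $y$ independent and uniform;
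2. a uniform element of $\mathcal U$;
3. the distribution $R$.

Then read this word letter by letter. After each letter, including the last, an independent coin *cuts* the step with probability $1/L$, and reading stops. The step is the word that was read.

The whole word is read with probability at least $(1-1/L)^{L-1}\ge1/3$. Hence
$$\text{the law of }U\text{ is at least }\tfrac19\text{ times the law of each source.}\tag{2}$$

Steps $U_1,U_2,\dots$ are always independent. Let $W^{(s)}$ be a product of $G$ steps, where $G$ is independent of the steps and $\Pr[G=g]=\frac1s(1-\frac1s)^g$ for $g\ge0$.

We first show that polynomially many steps suffice to reach rank below $\varepsilon n$.

**Lemma 4.** Let $S$ be a finite set with symmetric weights $\omega(x,y)\ge0$, where $\omega(x,x)=0$. Let $\omega(X)$ be the total weight of the unordered pairs in $X\subseteq S$, and put $\Psi(X)=|X|-\omega(X)$. If $\max\Psi>6|S|/7$, then some element of $S$ belongs to every $X$ with $\Psi(X)>\max\Psi-1/2$.

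*Proof.* Write $\omega(y,I)=\sum_{x\in I}\omega(y,x)$. Let $I\subseteq S$ maximize
$$\Theta(I)=|I|/2-\omega(I)-\sum_{y\in S}\min\{3,\omega(y,I)\}.$$
A maximizer $X_0$ of $\Psi$ has $\Theta(X_0)\ge|X_0|/2-3(|S|-\Psi(X_0))>0$. So $I\neq\emptyset$.

Let $\Psi(X)>\max\Psi-1/2$ and put $Y=I\setminus X$. Each $y\in X$ has $\omega(y,X)<3/2$, as we see by deleting $y$ from $X$. Therefore $\Theta(I)\ge\Theta(I\cap X)$ gives
$$|Y|/2\ge\omega(Y)+\sum_{y\in X}\min\{1,\omega(y,Y)\}.$$
Add $Y$ to $X$, and delete those $y\in X$ with $\omega(y,Y)\ge1$. By the last inequality this increases $\Psi$ by at least $|Y|/2$. Hence $Y=\emptyset$. ∎

**Lemma 5.** For every $R$, a product of $M_0$ steps has rank less than $\varepsilon n$ with probability at least $1/2$.

*Proof.* Suppose that a product of $j\ge1$ steps has rank at most $r$ with probability at least $1/2$, where $r\ge\varepsilon n$. We prove the same statement with $n^8j$ and $0.9r$ in place of $j$ and $r$. Iterating from $j=1$, $r=n$ then proves the lemma.

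Put $s=n^4j$ and $h(x,y)=\Pr[xW^{(s)}=yW^{(s)}]$. Then $h(x,y)\ge(1-1/s)\,\mathbb E\,h(xU,yU)$. For a multiset $X$ of states let $\Psi(X)=|X|-2\sum h(x,y)$, summing over its unordered pairs of entries. Deleting a repeated entry increases $\Psi$ by at least 1. So every multiset whose value is within $1/2$ of the maximum $\Psi^*$ is a set.

Let $X$ be a maximizer, and count its images with multiplicity. Its sum $2\sum h$ is at most $n$, so
$$\mathbb E\big[\Psi^*-\Psi(XU_1\cdots U_{j+1})\big]\le n\big((1-1/s)^{-j-1}-1\big)=O(n^{-3}).\tag{3}$$

Suppose that $\Psi^*>6r/7+1/2$, and let $v$ be any word of rank at most $r$. We claim that $\Psi(Xuv)\le\Psi^*-1/2$ for some $u\in\mathcal U$. Otherwise Lemma 4, applied to $S=Qv$, gives a state $\zeta$ such that
$$|\{x\in X:xuv=\zeta\}|=1\tag{4}$$
for all $u\in\mathcal U$.

The multiplicity vector of $Xu$ has coordinate sum $|X|$, so (4) is a homogeneous linear condition on that vector. It therefore holds for all $u$ with $|u|<n$. The spans of these vectors for $|u|\le i$ increase strictly with $i$ until they stabilize, which happens by $i=n-1$. So (4) holds for all words $u$. But for a reset word its left side is $0$ or $|X|\ge2$. This proves the claim.

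By the claim and (2), the left side of (3) is at least $\frac12\cdot\frac1{9n^2}\cdot\frac12$, a contradiction. Thus $\Psi^*\le6r/7+1/2$.

It follows that every set of more than $0.9r$ states contains distinct $x,y$ with $h(x,y)\ge n^{-2}$. Apply independent copies of $W^{(s)}$ until the rank is at most $0.9r$. The expected number of copies is at most $n^3$, so by Wald's identity the expected number of steps is at most $n^7j$. Markov's inequality completes the proof. ∎

## 4. Choosing the third source

Put $\beta=\lceil3/\eta^2\rceil$. A *horizon* is one of the numbers $\beta,\beta^2,\dots$ that does not exceed $M_0$. There are $O(\lambda)$ horizons. For a horizon $s$, a set $K\subseteq Q$ and a word $u$, define
$$f_s(K)=\Pr[K\cap QW^{(s)}\ne\emptyset],$$
$$V_s(u)=\mathbb E\sum_{\zeta\in Q}\Big(f_s\big(\zeta(uW^{(s)})^{-1}\big)-f_s\big(\zeta(W^{(s)})^{-1}\big)\Big)^2.$$

**Lemma 6.** We can choose $R$ so that $V_s(u)=O(n\lambda/s)$ for every horizon $s$ and every word $u$ with $|u|\le L$.

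*Proof.* First let $R$ be arbitrary, and write $f=f_s$ and $W=W^{(s)}$. Removing the last step of $W$ gives
$$f(K)=\tfrac1s\mathbf 1_{K\neq\emptyset}+(1-\tfrac1s)\,\mathbb Ef(KU^{-1}).$$
Hence $f(K)-\mathbb Ef(KU^{-1})\le1/s$.

Let $\Phi(w)=\sum_\zeta f(\zeta w^{-1})^2\in[0,n]$. Removing the first step of $W$ gives $\mathbb E\Phi(UW)-\mathbb E\Phi(W)\le n/s$ in the same way. The identity $(b-a)^2=b^2-a^2+2a(a-b)$ now yields $\mathbb EV_s(U)\le3n/s$.

By (2), the function $\mathcal V_R(u)=\sum_s sV_s(u)$ therefore has mean $O(n\lambda)$ under $R$. It depends continuously on $R$, which ranges over a finite-dimensional simplex. Apply Kakutani's fixed point theorem to the correspondence that sends $R$ to the set of distributions supported on the maximizers of $\mathcal V_R$. At a fixed point, the maximum of $\mathcal V_R$ equals its mean under $R$. ∎

Fix such an $R$ from now on.

## 5. Choosing the scales

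### Runs

A *$t$-run* starts at an ordered pair of level in $[1,t]$ and applies steps to it. It *dies* at the end of the first step after which the level lies outside $[1,t]$.

A *record* occurs when a letter, read before death, brings the pair to a level lower than all its earlier levels. The number of records equals the largest drop below the starting level. Distinct records occur at distinct pairs.

A *hit* is a record that is immediately followed by a cut, so a hit ends a step. For any set of pairs, the expected number of hits in that set is $1/L$ times the expected number of records in it.

Let $e(t,m)$ be the maximum, over starting pairs, of the expected number of records in the first $m$ steps of a $t$-run. Clearly $e(t,m)\le\min\{t,Lm\}$.

We often restart a run at the end of a step. Every later record or hit of the original run is also one of the restarted run.

**Lemma 7.** Let $m\le M_0$ and $\sigma(t,m)=\lambda^2(2e(t,m)+L)+L$. Each of the following holds except with negligible probability.

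(a) In $m$ steps, a given $t$-run has at most $\lambda^2(2e(t,m)+L)$ records and at most $\lambda^2(2e(t,m)/L+1)$ hits.

(b) For all pairs $p$ and all $i\le m$, we have $\ell(pU_1\cdots U_i)\ge\min\{\ell(p),t\}-\sigma(t,m)$.

*Proof.* (a) The number of records exceeds $2e(t,m)$ with probability at most $1/2$. At the end of the step in which it first does so, it is at most $2e(t,m)+L$. Restart there, and repeat $\lambda^2$ times. The same argument applies to hits, of which there is at most one per step.

(b) Suppose that the inequality fails for $p$ and $i$, and put $\tau=\min\{\ell(p),t\}$. Let $j<i$ be the last index with $\ell(pU_1\cdots U_j)\ge\tau$. The $t$-run started after step $j+1$ begins at level at least $\tau-L\ge1$, and it does not die by exceeding $t$ up to step $i$. So it has more than $\sigma(t,m)-L$ records. Apply (a) with a union bound over starting pairs and times. ∎

### The fastest descent

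Put $t_0=\lceil n^{2-\gamma/3}\rceil$. By Lemma 5, two states of $T$ merge within $M_0$ steps with probability at least $1/2$. Since $T$ is $t_0$-separated, Lemma 7(b) forces $\sigma(t_0,M_0)\ge t_0$. Hence $e(t_0,M_0)\ge t_0/(3\lambda^2)$.

Put $a=\gamma/(20C)$. Choose integers $t\ge t_0$ and $1\le M\le M_0$ that maximize
$$\frac{e(t,M)}{t^2M^a},$$
and write $\delta=e(t,M)$. The maximum exists because $e(t,M)\le t$. Comparison with $(t_0,M_0)$ gives
$$t\ge\delta\ge\Big(\frac t{t_0}\Big)^2\,\frac{t_0\,n^{-\gamma/20}}{3\lambda^2}.$$
It follows that
$$2t\le D,\qquad\delta\ge n^{2-2\gamma/5},\qquad M\ge\delta/L\ge n^{3\gamma/5}.\tag{5}$$

Put $b=4/a$ and
$$m=\lfloor M\lambda^{-b}\rfloor,\qquad k=\lfloor M\lambda^{-(b+4)/a}\rfloor.$$
For large $n$ we have $1/a\le\lambda^{1/9}$. So $1\le k\le m\le M$ and $M/k=n^{o(\gamma)}$. The maximality of $(t,M)$ gives
$$e(t,m)\le\frac{\delta}{\lambda^4},\qquad e(2t,m)\le\frac{4\delta}{\lambda^4},\qquad e(t,k)\le\frac{2\delta m}{M\lambda^4}.\tag{6}$$

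Put $\sigma=\sigma(2t,m)$. By (5) and (6), $\sigma=O(t/\lambda^2)$. Call a word $w$ *slow* if every pair $p$ with $\ell(pw)<2t-\sigma$ satisfies
$$\ell(p)\le\ell(pw)+\sigma.$$
By Lemma 7(b), a product of at most $m$ steps is slow except with negligible probability.

### The horizon

Let $\rho(s)=\mathbb E|QW^{(s)}|$. Among the $\beta+1$ largest horizons not exceeding $k/\lambda^2$, there are two consecutive ones $s,\beta s$ with $\rho(s)-\rho(\beta s)\le n/\beta$. Fix this $s$. Since $\beta^{\beta+1}=n^{o(\gamma)}$, we have $M/s=n^{o(\gamma)}$.

Write $W=W^{(s)}$ and $f=f_s$. Except with negligible probability, $W$ has at most $k$ steps and is slow. Define
$$\Gamma(w)=\{\zeta:f(\zeta w^{-1})\ge1-\eta\}\subseteq Qw,\qquad S=QW,\qquad\Gamma=\Gamma(W).$$

Let $W'$ be an independent copy of $W$. An independent $W^{(\beta s)}$ has fewer steps than $W'W$ with probability at most $2/\beta$. Expected rank is nonincreasing in the number of steps, so
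$$\mathbb E\sum_{\zeta\in S}\big(1-f(\zeta W^{-1})\big)=\rho(s)-\mathbb E|QW'W|\le3n/\beta\le\eta^2n.$$
When $W$ is slow, $TW$ is an $L$-separated set of size $|T|$. In that case $|S|\ge\varepsilon n$ and $|S\cap H|\ge\varepsilon n/2$. Therefore
$$\mathbb E|S\setminus\Gamma|\le\eta n,\qquad\mathbb E|\Gamma|\ge(\varepsilon-2\eta)n,\qquad\mathbb E|\Gamma\cap H|\ge(\varepsilon/2-2\eta)n.\tag{7}$$

## 6. A state with many partners

Define
$$d_\tau(\zeta,w)=|\{x\in\Gamma(w):0<\ell(x,\zeta)\le\tau\}|,\qquad t_1=t+\sigma+n.$$

**Lemma 8.** Some state $q$ satisfies $\mathbb E\,d_{t_1}(qW,W)=\Omega(n^{1+\gamma/5}/M)$.

*Proof.* Put $\kappa=\delta/(4n^2)$ and $N=\delta m/(4LM)$. By (5),
$$N\ge\kappa N\ge\frac{n^{\gamma/5}m}{16M}\ge n^{\gamma/6}.\tag{8}$$
All runs in this proof are $t$-runs.

**Part 1: many hits occur at rich states.** Call a pair *durable* if its level is in $[1,t]$ and the run from it survives $m$ steps with probability greater than $1/2$. Call a state $z$ *rich* if $(y,z)$ is durable for at least $\kappa n$ states $y$.

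Let $\varphi$ be the maximum, over starting pairs, of the expected number of hits at non-durable pairs in $M$ steps. Restart at the first such hit. The next $m$ steps contain at most $e(t,m)/L$ hits in expectation, and the run survives them with probability at most $1/2$. Thus
$$\varphi\le1+e(t,m)/L+\varphi/2.$$
So the expected number of records at non-durable pairs is at most $2L+2e(t,m)=o(\delta)$.

There are at most $\kappa n^2=\delta/4$ durable pairs whose second coordinate is not rich, and each is a record at most once. Hence a run attaining $e(t,M)$ has, in expectation, at least $\delta/2$ records with rich second coordinate, and so at least $\delta/(2L)$ such hits.

Split the $M$ steps into at most $2M/m$ blocks of length at most $m$, and restart at each block. We obtain a pair $(y_0,z_0)$ whose run has, in expectation, at least $N$ such hits in its first $m$ steps.

For $0\le i\le m$ put
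$$z_i=z_0U_1\cdots U_i,\qquad F_i=U_{i+1}\cdots U_m,$$
whether or not the run is alive. Let $\mathcal F_i$ be the $\sigma$-algebra generated by $U_{i+1},\dots,U_m$.

**Part 2: an entropy bound.** For $\zeta\in Q$ let
$$Y_i(\zeta)=\Pr[z_m=\zeta\mid\mathcal F_i].$$
This is a martingale as $i$ decreases, and $Y_0(\zeta)\in\{0,1\}$. Put
$$\xi_i(\zeta)=\mathbb E[Y_{i-1}\log Y_{i-1}-Y_i\log Y_i\mid\mathcal F_i]\ge0.$$
Then $\mathbb E\sum_{\zeta,i}\xi_i(\zeta)$ is the entropy of $z_m$, which is at most $\log n$. The inequality $y\log(y/x)-y+x\ge(\sqrt y-\sqrt x)^2$ gives, for $j<i$,
$$\mathbb E\big[(\sqrt{Y_j}-\sqrt{Y_i})^2\mid\mathcal F_i\big]\le\mathbb E[\xi_{j+1}+\dots+\xi_i\mid\mathcal F_i].\tag{9}$$

For each $\zeta$ we define alarms and masked times. The times $1,\dots,k$ are *masked*. Scan $i=m,m-1,\dots,k+1$. Time $i$ is an *alarm* if it is not masked and
$$\Pr\big[Y_{i-1-k}(\zeta)\le Y_i(\zeta)/4\mid\mathcal F_{i-1}\big]\ge\varepsilon/4.$$
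An alarm at $i$ masks the times $i-k,\dots,i-1$. These intervals are disjoint for distinct alarms. The event that $i$ is masked lies in $\mathcal F_i$, and the event that $i$ is an alarm lies in $\mathcal F_{i-1}$.

If $Y_{i-1-k}\le Y_i/4$, then
$$\big(\sqrt{Y_i}-\sqrt{Y_{i-1}}\big)^2+\big(\sqrt{Y_{i-1}}-\sqrt{Y_{i-1-k}}\big)^2\ge\tfrac18\max\{Y_i,Y_{i-1}\}.$$
Sum the left side over all $\zeta$ and all alarms. By (9) and disjointness, each of its two terms contributes at most $\log n$ in expectation. Hence
$$\mathbb E\sum_\zeta\ \sum_{i\text{ alarm for }\zeta}\max\{Y_i(\zeta),Y_{i-1}(\zeta)\}\le\frac{64\log n}\varepsilon.\tag{10}$$

**Part 3: few hits are masked.** The expected number of alarms for the actual endpoint $\zeta=z_m$ equals $\mathbb E\sum_\zeta\sum_{i\text{ alarm}}Y_{i-1}(\zeta)$. By (10) this is $O(\lambda)$.

By Lemma 7(a), (6) and (8), except with negligible probability every interval of $k$ steps contains $O(N/\lambda^2)$ hits. So the expected number of hits at times masked for $z_m$ is $O(N/\lambda)=o(N)$.

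Let $\mu(i,z)$ be the probability that $i$ is masked for $zF_i$. The history up to step $i$ is independent of $\mathcal F_i$. So the expected number of hits at times $i$ with $\mu(i,z_i)>1/4$ is also $o(N)$. By Part 1,
$$\sum_i\Pr[z_i\text{ is rich and }\mu(i,z_i)\le1/4]\ge N/2.$$

Let $y$ be an independent uniform state, and put
$$Z_i=\{\zeta:\ i\text{ is not masked for }\zeta,\ \text{and }0<\ell(yF_i,\zeta)\le t\}.$$
If $z$ is rich and $\mu(i,z)\le1/4$, then $\Pr[zF_i\in Z_i]\ge\kappa(\frac12-\frac14)$. Therefore
$$\sum_{i>k}\mathbb E\sum_{\zeta\in Z_i}Y_i(\zeta)=\sum_{i>k}\Pr[z_m\in Z_i]\ge\kappa N/8.\tag{11}$$

**Part 4: move a typical state to $y$.** By (7), the set $X=\{x:\Pr[x\in\Gamma]\ge\varepsilon/2\}$ has at least $\varepsilon n/3$ elements. Let $x$ be another independent uniform state.

In the $i$th term of (11), replace the step $U_i$ by $u_{xy}$. This changes neither $Z_i$ nor $Y_i$. Let $Z_i'$ consist of those $\zeta\in Z_i$ for which $i$ is not an alarm after the replacement. By (2) and (10), the discarded terms have total expectation $O(\lambda)$. By (8), we conclude that
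$$\sum_{i>k}\mathbb E\Big[\mathbf 1_{x\in X}\sum_{\zeta\in Z_i'}Y_i(\zeta)\Big]=\Omega(\kappa N).\tag{12}$$

Fix $i>k$, and condition on $x\in X$, $y$ and $\mathcal F_i$. Let $G$ be an independent variable distributed as the number of steps of $W$. Let $\mathcal E_i$ be the event
$$G\le k\quad\text{and}\quad x\in\Gamma(U_{i-G}\cdots U_{i-1}).$$
It depends only on $G$ and $U_{i-k},\dots,U_{i-1}$. Its probability is at least $\varepsilon/2$ minus a negligible quantity.

For $\zeta\in Z_i'$, the event $Y_{i-1-k}(\zeta)\le Y_i(\zeta)/4$ has conditional probability less than $\varepsilon/4$. So, still conditionally and with $U_i=u_{xy}$,
$$\Pr[\mathcal E_i\text{ and }z_{i-1}u_{xy}F_i=\zeta]=\mathbb E[\mathbf 1_{\mathcal E_i}Y_{i-1-k}(\zeta)]\ge\frac\varepsilon5\cdot\frac{Y_i(\zeta)}4.$$

If $z_{i-1}u_{xy}F_i\in Z_i$, then $u_{xy}F_i$ takes the pair $(x,z_{i-1})$ to a pair of level in $[1,t]$. When $F_i$ is slow, this implies $0<\ell(x,z_{i-1})\le t_1$. Sum over $\zeta\in Z'_i$, remove the conditioning and use (12). This gives
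$$\sum_{i>k}\Pr[\mathcal E_i\text{ and }0<\ell(x,z_{i-1})\le t_1]=\Omega(\kappa N).$$

Given $G=g$, the state $z_{i-1-g}$ is independent of the next $g$ steps. Substituting $j=i-1-g$ therefore bounds the left side by
$$\frac1n\sum_{j=0}^{m-1}\sum_{q\in Q}\Pr[z_j=q]\ \mathbb E\,d_{t_1}(qW,W)\le\frac mn\max_q\mathbb E\,d_{t_1}(qW,W).$$
The maximum is thus $\Omega(n\kappa N/m)$, and (8) completes the proof. ∎

## 7. Proof of Proposition 3

### An upper bound on degrees

Put $B=n\lambda^2/s$, so that $B=n^{1+o(\gamma)}/M$. For $\tau\ge t_1$, let $\Delta(\tau)$ be the largest integer $d$ for which some state $q$ satisfies
$$\mathbb E\big[d_\tau(qW,W)\,\mathbf 1_{d_\tau(qW,W)\ge d}\big]\ge B.\tag{13}$$
At least half of the mean of a nonnegative random variable comes from values that are at least half the mean. So Lemma 8 shows that $\Delta(\tau)$ exists and that $\Delta(\tau)\ge B/\eta$.

The function $\Delta(\tau)$ is nondecreasing and takes values in $[1,n]$. The interval $[t_1,3t/2]$ contains $\Omega(\lambda^2)$ consecutive intervals of length $\sigma+L$. Hence one of them, say $[\tau,\tau']$, satisfies $\Delta(\tau')\le(1+\eta)\Delta(\tau)$. Write $\Delta=\Delta(\tau)$.

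Every element of $S$ has the form $qW$. By the maximality of $\Delta(\tau')$, those values $d_{\tau'}(\zeta,W)$ with $\zeta\in S$ that exceed $\Delta(\tau')$ have expected sum at most $nB$. So every random subset $Z\subseteq S$ satisfies
$$\mathbb E\sum_{\zeta\in Z}d_{\tau'}(\zeta,W)\le(1+\eta)\Delta\,\mathbb E|Z|+nB\le\Delta\big(\mathbb E|Z|+2\eta n\big).\tag{14}$$

### A matching lower bound after any short word

For $x\in Q$ and $|v|\le L/2$, put
$$A(x,v)=\{z:0<\ell(xv,zv)\le\tau+\sigma+n\}.$$
Since $n\le L/2$, every $z\in A(x,v)$ satisfies $0<\ell(x,z)\le\tau'$. We claim that
$$\mathbb E\big[\mathbf 1_{x\in\Gamma}\,|A(x,v)\cap S|\big]\ge\Delta\big(\Pr[x\in\Gamma]-3\eta\big).\tag{15}$$

Let $q$ satisfy (13) for $\tau$ and $d=\Delta$. Put $u=v\,u_{xv,q}$, so that $xu=q$ and $|u|\le L$. Call $\zeta\in\Gamma(w)$ *spoiled* if $f(\zeta(uw)^{-1})<1-2\eta$. By Lemma 6, the expected number of spoiled states for $w=W$ is $O(n\lambda/s)=o(\eta B)$.

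There is therefore a slow outcome $w$ of $W$ with $d_\tau(qw,w)\ge\Delta$ and with at most $\eta\,d_\tau(qw,w)$ spoiled states. Indeed, otherwise the left side of (13) would be $o(B)$.

For this fixed $w$, at least $(1-\eta)\Delta$ unspoiled states $\zeta\in\Gamma(w)$ satisfy $0<\ell(qw,\zeta)\le\tau$. Their preimages $K=\zeta(uw)^{-1}$ are disjoint. They are contained in $A(x,v)$, because $w$ is slow and $|u_{xv,q}|<n$. Each of them meets the random set $S$ with probability $f(K)\ge1-2\eta$. Hence
$$\Pr[x\in\Gamma\text{ and }K\cap S\ne\emptyset]\ge\Pr[x\in\Gamma]-2\eta.$$
Summing over these sets $K$ proves (15).

### Counting

If $x$ is not absorbing, let $v_x$ be a word witnessing this. Otherwise let $v_x$ be the empty word. Put $A_x=A(x,v_x)$. Since $\tau+\sigma+n\le2t\le D$, we have $A_x\cap H=\emptyset$ whenever $x$ is not absorbing.

Let
$$\mathcal P=\{(x,z)\in\Gamma\times S:0<\ell(x,z)\le\tau'\}.$$
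By (14) and (7), $\mathbb E|\mathcal P|\le\Delta(\mathbb E|\Gamma|+3\eta n)$. By (15), the expected number of pairs in $\mathcal P$ with $z\in A_x$ is at least $\Delta(\mathbb E|\Gamma|-3\eta n)$. Consequently
$$\mathbb E\,|\{(x,z)\in\mathcal P:z\notin A_x\}|\le6\eta\Delta n.\tag{16}$$

Let $\mathcal P_H$ be the set of pairs $(x,z)\in\mathcal P$ with $z\in\Gamma\cap H$. We estimate its expected size in two ways.

For a lower bound, apply (15) to each $z\in H$. By (7), the expected number of pairs $(x,z)\in S\times(\Gamma\cap H)$ with $0<\ell(x,z)\le\tau'$ is at least $(\varepsilon/2-5\eta)\Delta n$. By (14) with $Z=S\setminus\Gamma$, the pairs with $x\notin\Gamma$ contribute at most $3\eta\Delta n$. Hence
$$\mathbb E|\mathcal P_H|\ge(\varepsilon/2-8\eta)\Delta n.$$

For an upper bound, let $\alpha$ be the number of absorbing states. A pair in $\mathcal P_H$ with $x$ not absorbing has $z\notin A_x$, so it is counted in (16). By (14), the pairs with $x$ absorbing contribute at most $\Delta(\alpha+2\eta n)$. Hence
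$$\mathbb E|\mathcal P_H|\le\Delta(\alpha+8\eta n).$$

Together these give $\alpha\ge(\varepsilon/2-16\eta)n=\varepsilon n/4$. This proves Proposition 3, and with it Theorems 1 and 2. ∎
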